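# Threefold automorphisms with distinct dynamical degrees are Kummer examples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lesieutre proved that a positive entropy automorphism of a smooth projective threefold with $K_X\not\equiv0$ has an iterate that is imprimitive or descends under a divisorial contraction. His argument stops at the first singular model. We classify up to birational conjugacy all automorphisms of projective threefolds with $\lambda_1\neq\lambda_2$, with no restriction on the singularities: they come from cyclic quotients of abelian threefolds. We also obtain new constraints when $\lambda_1=\lambda_2$, extend Lesieutre's theorem to terminal threefolds, and settle the rationally connected case of the Dinh–Sibony maximal rank problem for projective threefolds.

## 1. Introduction

We work over $\mathbb C$. Let $f$ be an automorphism of a normal projective threefold $X$. Its dynamical degrees are $\lambda_1(f)$, the spectral radius of $f^*$ on $N^1(X)$, and $\lambda_2(f)=\lambda_1(f^{-1})$. They are unchanged by equivariant generically finite maps. The map $f$ has *positive entropy* if $\lambda_1>1$. In that case there are nonzero nef classes $D_\pm$ with
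$$f^*D_+=\lambda_1D_+,\qquad f^*D_-=\lambda_2^{-1}D_- .$$
The map $f$ is *imprimitive* if it descends to a birational self-map under a dominant rational map from $X$ to a curve or a surface. Otherwise it is *primitive*.

### Previous results

Zhang [Z1] showed that a threefold with a primitive automorphism of positive entropy is rationally connected or has Kodaira dimension zero. The strongest general structure theorem I know is the following.

**Theorem (Lesieutre [Le]).** *If $X$ is smooth and $f$ has positive entropy, then after replacing $f$ by an iterate, either* (1) *$K_X\equiv0$, or* (2) *$f$ is imprimitive, or* (3) *$f$ descends under a divisorial contraction to a terminal threefold.*

As Lesieutre stresses, this is not a classification. In case (3) the new threefold may be singular, and the theorem then says nothing about it.

Oguiso and Truong [OT] deduced from the product formula [DN] that **$\lambda_1\ne\lambda_2$ implies primitivity**. They constructed such automorphisms on rational and Calabi–Yau threefolds, using torus quotients. Truong [Tr] and Lo Bianco [LB] found cohomological constraints.

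Torus quotient theorems are known for actions of $\mathbb Z^2$ whose nontrivial elements all have positive entropy. They require that $X$ is not rationally connected, or another extra hypothesis; see [Z2], [HTZ] and the recent account in [Li].

### New results

**Theorem A.** *Let $f$ be an automorphism of a normal projective threefold $X$ with $\lambda_1(f)\neq\lambda_2(f)$. Then there are*

- *an abelian threefold $A$,*
- *a finite cyclic group $G$ acting on $A$, freely outside a finite set, and*
- *a birational map $X\dashrightarrow A/G$,*

*such that $f$ is induced by an automorphism of $A$ normalizing $G$. The same holds, with the same birational map, for every automorphism of $X$ commuting with $f$.*

So when $\lambda_1\neq\lambda_2$, the map $f$ is conjugate to an automorphism of a threefold with isolated cyclic quotient singularities and $K\equiv0$. No iterate is needed, and no analogue of alternative (3) remains.

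When $\lambda_1=\lambda_2>1$, the classes $D_\pm$ are unique up to scale. Hence the sign of $\delta=K_X\cdot D_+\cdot D_-$ is well defined. A *Salem number* here is a real algebraic integer $\lambda>1$ that is conjugate to $1/\lambda$ and whose other conjugates, if any, have modulus one.

**Theorem B.** *Let $f$ be a primitive automorphism of a smooth projective threefold $X$ with $\lambda_1=\lambda_2>1$. Then $\delta\ge0$. If $\delta=0$, then:*

1. *$K_X$ is numerically a linear combination of periodic surfaces on which $D_\pm$ are numerically trivial;*
2. *if $\lambda_1$ is a Salem number, $X$ is birational to a terminal threefold with $K\equiv0$.*

**Theorem C.** *Let $f$ be a positive entropy automorphism of a $\mathbb Q$-factorial terminal projective threefold $X$. After replacing $f$ by an iterate, one of* (1), (2), (3) *holds, or*

(4) *$K_X$ is not nef and every $K_X$-negative extremal ray is flipping.*

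*Case* (4) *does not occur if $X$ is Gorenstein.*

Theorem C contains the theorem of Lesieutre stated above. Case (4) does occur, for the terminal threefold in [Le, §7].

**Corollary D.** *Suppose $\mathbb Z^2$ acts on a normal projective threefold and every nontrivial element has positive entropy. Then the action is birationally conjugate to an action on a cyclic quotient $A/G$ as in Theorem A, induced by automorphisms of $A$.*

I do not obtain a full classification when $\lambda_1=\lambda_2$. If $\delta>0$, only Theorem C applies. If $\delta=0$ and $\lambda_1$ is not a Salem number, I do not construct a klt model with $K\equiv 0$.

**Sources of ideas.** Lemma 2.1 is a variant of the ampleness criterion in [dFKL]. For big classes, kernel descriptions like Proposition 2.3 also appear in [Hu]; the non-big case is the one that matters most here. Xie [Xi] uses Siu's inequality to produce big classes from dynamical degrees. Section 4.3 is an instance of the equality case of the Bogomolov inequality; compare [Ch]. The rationality argument in Section 6 is Lesieutre's.

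## 2. Nef classes on threefolds

In this section $X$ is a smooth projective threefold. Products of two divisor classes are taken in $N_1(X)$, and
$$\ker D=\{L\in N^1(X):D\cdot L=0\}.$$
A curve class is *movable* if it is nonnegative on effective divisors. A product of two nef classes is movable. A nonzero movable class is positive on big classes.

We use four standard facts.

**(H) Hodge index.** For $D\ne0$ nef, the form $D\cdot x\cdot y$ has signature $(1,m)$ on $N^1(X)/\ker D$. If $D$ is ample, then $\ker D=0$.

**(L) Lorentz isometries.** Suppose an isometry of a form of signature $(1,m)$ has an eigenvalue off the unit circle. Then it is semisimple and has exactly two such eigenvalues, $r$ and $1/r$. They are real and simple, and their eigenlines are isotropic and not orthogonal to each other. An isometry with a nontrivial Jordan block for the eigenvalue $1$ has such a block of size $3$.

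**(S) Siu's inequality.** If $N$ is nef, $N^3=0$ and $L\cdot N^2>0$, then $L+tN$ is big for $t\gg0$. Indeed, write $L=H_1-H_2$ with $H_i$ ample. By [La, §2.2],
$$\operatorname{vol}(L+tN)\ge (tN+H_1)^3-3(tN+H_1)^2\cdot H_2=3t^2L\cdot N^2+O(t).$$
Consequently, if also $N^2\neq0$, every movable class $\alpha$ with $N\cdot\alpha=0$ is a multiple of $N^2$. This is because $\alpha$ is nonnegative on the half-space $L\cdot N^2>0$.

**(P) Perturbation.** Let $P$ be nef and big on a smooth surface, and let $Q$ be orthogonal to every curve orthogonal to $P$. Then $P+\varepsilon Q$ is nef for small $|\varepsilon|$. To see this, write $P$ as ample plus effective.

**Lemma 2.1.** *Let $H\subset X$ be a smooth very ample surface, and let $D\in N^1(X)$ be such that $D|_H$ is nef. Then $\operatorname{vol}(D)\ge D^3$. If equality holds, $D$ is nef.*

*Proof.* For $s\ge0$, put $D_s=D+sH$ and $g(s)=\operatorname{vol}(D_s)-D_s^3$.

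By [BFJ], the volume is $C^1$ on the big cone. At a rational big class $D'$, its derivative in the direction $H$ is three times the restricted volume $\operatorname{vol}_{X|H}(D')$. If $D'|_H$ is ample, then $\operatorname{vol}_{X|H}(D')\le D'^2\cdot H$. By continuity, $g'(s)\le0$ whenever $s>0$ and $D_s$ is big.

On the interval where $D_s$ is not big, $g=-D_s^3$ is also nonincreasing. Since $g(s)=0$ for $s\gg0$, we get $g(0)\geq0$.

Suppose $g(0)=0$. Then $g\equiv0$, so $\operatorname{vol}(D_s)=D_s^3$ is strictly increasing, and $D_s$ is big for $s>0$. Assume $D$ is not nef. Choose $s>0$, a curve $C$ with $D_s\cdot C<0$, and a point $x\in C\cap H$.

Embed $\Omega_X$ as a subbundle of $\mathcal O(lH)^{\oplus r}$. If an effective divisor $\Delta$ has multiplicity $m$ along $C$, its leading term is a nonzero section of $\operatorname{Sym}^m\Omega_X\otimes\mathcal O(\Delta)|_C$. Hence
$$\operatorname{mult}_x\Delta\ge m\ge-\frac{\Delta\cdot C}{l\,H\cdot C}.$$
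So there is $\eta>0$ such that, for all rational $D'$ near $D_s$, all sections of $nD'$ vanish at $x$ to order at least $\eta n$.

Shrink $\eta$ so that it is less than the Seshadri constants of these classes $D'|_H$ at $x$. Counting sections on the blow-up of $H$ at $x$ gives $\operatorname{vol}_{X|H}(D')\le D'^2\cdot H-\eta^2$. Thus $g'(s)<0$, a contradiction. ∎

Let $N$ be nef with $N^2\neq0$. An irreducible curve or surface is *$N$-trivial* if $N$ is numerically trivial on it. For a surface $S$, the Hodge index theorem shows that this is equivalent to $N\cdot S\cdot H=0$ for one ample $H$, and to $S\in\ker N$.

**Lemma 2.2.**

(a) *There are finitely many $N$-trivial surfaces $S_1,\dots,S_k$. For $H$ very ample, the matrix $(S_i\cdot S_j\cdot H)$ is negative definite.*

(b) *Suppose $N$-trivial curves do not cover $X$. If $H$ is very general in a very ample linear system, the $N$-trivial curves in $H$ are exactly the curves $S_i\cap H$.*

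(c) *Suppose $N$-trivial curves cover $X$. Then exactly one passes through a general point, and these curves are the fibres of a rational map to a surface.*

*Proof.* (a) Any finitely many such surfaces cut distinct irreducible curves on a general $H$. These curves are orthogonal to the nef and big class $N|_H$, so their intersection matrix is negative definite. In particular, the surfaces are linearly independent in $N^1(X)$.

(b) The $N$-trivial curves form countably many families, each sweeping out a curve or a surface. A very general $H$ contains none of the swept-out curves and meets each swept-out surface $S$ in an irreducible curve. So an $N$-trivial curve in $H$ equals some $S\cap H$, and then $S$ is $N$-trivial.

(c) Choose a smooth projective threefold $\mathcal C$, a generically finite morphism $p:\mathcal C\to X$, and a fibration of $\mathcal C$ over a surface whose general fibres are irreducible and $p^*N$-trivial. Let $x\in X$ be general. Then $x$ lies on no $S_i$, the map $p$ is étale over $x$, and $p^{-1}(x)$ lies in smooth fibres.

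Let $C$ be an $N$-trivial curve through $x$, and let $z\in p^{-1}(x)$. Take a curve $C'$ through $z$ mapping onto $C$. Suppose $C'$ is not the fibre through $z$. Then the fibres meeting $C'$ sweep out a surface through $z$.

On a resolution of this surface, $p^*N$ is nef and trivial on the fibres. So it is a multiple of the fibre class, and it is zero because it is trivial on $C'$. The image of the surface is then an $N$-trivial surface through $x$, which is impossible.

Hence $C$ is the image of the fibre through $z$, for every $z\in p^{-1}(x)$. This proves uniqueness, and $x\mapsto[C]$ is the required rational map to the Chow variety. ∎

Let $\Sigma$ be the span of the classes $S_i$, and define the linear subspace
$$W=\{w\in\ker N:\ N\pm\varepsilon w\text{ are nef for some }\varepsilon>0\}.$$
For $w\in W$ and any ample $H$, we have $(N\pm\varepsilon w)\cdot S_i\cdot H\geq0$. Hence $w\cdot S_i=0$.

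**Proposition 2.3.** *If $N$-trivial curves do not cover $X$, then $\ker N=\Sigma\oplus W$. If $N^3>0$, then $W=0$. If $N^3=0$, there is a Euclidean norm on $W$ with*
$$w^2=-\|w\|^2N^2\qquad(w\in W).$$

*Proof.* Lemma 2.2(a) gives $\Sigma\cap W=0$.

Take $H$ as in Lemma 2.2(b), and let $L\in\ker N$. There is $E\in\Sigma$ such that $w=L-E$ satisfies $w\cdot S_i\cdot H=0$ for all $i$. By (P), $(N+\varepsilon w)|_H$ is nef for small $\varepsilon$ of either sign. Lemma 2.1 gives
$$\operatorname{vol}(N+\varepsilon w)\ge(N+\varepsilon w)^3=N^3+\varepsilon^3w^3.$$

On the other hand, $(N+\varepsilon w)\cdot N^2=N^3$ implies $\operatorname{vol}(N+\varepsilon w)\le N^3$. If $N^3>0$, this is the Khovanskii–Teissier inequality for big classes. If $N^3=0$, it holds because $N^2$ is positive on big classes.

Using both signs of $\varepsilon$, we get $w^3=0$ and equality in Lemma 2.1. So $N+\varepsilon w$ is nef, and $w\in W$.

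Now let $w\in W$ be arbitrary. The argument above applies to it with $E=0$.

If $N^3>0$, the nef and big classes $N$ and $N+\varepsilon w$ give equality in the Khovanskii–Teissier inequality. They are therefore proportional [BFJ, Theorem D], so $w=0$.

If $N^3=0$, the class $(N+\varepsilon w)^2=N^2+\varepsilon^2w^2$ is movable and orthogonal to $N$. By (S), $w^2$ is a multiple of $N^2$. By (H), $w^2\cdot H<0$ unless $w=0$. ∎

## 3. The action on divisor classes

Let $X$ be smooth and let $f$ have positive entropy. Replacing $f$ by $f^{-1}$ if necessary, assume $\lambda_1\ge\lambda_2$. Put
$$a=\lambda_1,\qquad b=\lambda_2/\lambda_1,\qquad c=1/\lambda_2 .$$
Then $abc=1$, and log-concavity of dynamical degrees gives $c\le b\le1<a$.

The eigenvalues of $f^*$ have moduli in $[c,a]$ on $N^1(X)$, and in $[1/a,1/c]$ on $N_1(X)$. Since $a^2>1/c$, all products of $a$-eigenvectors vanish. In particular $D_+^2=0$, and by (H) the $a$-eigenspace is a line. Set
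$$N=D_++D_-,\qquad \gamma=D_+\cdot D_- .$$
By (H), $\gamma\ne0$. Also $f^*\gamma=b^{-1}\gamma$.

A subvariety is $N$-trivial exactly when both $D_+$ and $D_-$ are trivial on it. So $f$ permutes the $N$-trivial curves, and it permutes the finitely many surfaces $S_i$.

**Lemma 3.1.** *Suppose $f$ is primitive.*

(a) *If $q(X)>0$, the Albanese map is birational.*

(b) *$N$-trivial curves do not cover $X$.*

(c) *If $q(X)=0$, only finitely many prime divisors $S$ satisfy $S\cdot\gamma=0$.*

*Proof.* (a) This is in [Z1]. The Albanese map is equivariant, so its image has dimension $3$, and $\kappa(X)\ge0$. The Iitaka fibration is equivariant and $f$ has infinite order, so $\kappa(X)=0$. By [Ka], the Albanese map is then surjective with connected fibres.

(b) Otherwise Lemma 2.2(c) gives an equivariant rational map to a surface.

(c) Consider the rational functions whose polar divisor has $\gamma$-degree zero. Since $\gamma$ is movable and is an eigenclass, they form an $f$-stable subfield of $\mathbb C(X)$.

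This field has transcendence degree at most $2$, because the sum of the polar divisors of three algebraically independent functions is big. By primitivity, the field is $\mathbb C$.

The group $\operatorname{Pic}X$ is finitely generated. So infinitely many prime divisors of $\gamma$-degree zero would satisfy a nontrivial linear equivalence, giving a nonconstant element of the field. ∎

Put $\mathcal K=\ker D_+\cap\ker D_-$ and $W_0=W\cap\mathcal K$.

**Proposition 3.2.** *Suppose $f$ is primitive and $N^3=0$. Then $D_-^2=0$, $\mathcal K=\Sigma\oplus W_0$, and the following hold.*

(a) *Every eigenvalue of $f^*$ on $N^1(X)/\Sigma$ has modulus in $\{a,b,c,a^{-1/2},b^{-1/2},c^{-1/2}\}$.*

(b) *If $b<1$, there is a class $L$ with $f^*L=bL$ and $L\cdot\gamma>0$.*

(c) *If $b=1$, every periodic class orthogonal to $\gamma$ lies in $\mathcal K$. Moreover, every eigenvector whose eigenvalue has modulus one and is not a root of unity lies in $W_0\otimes\mathbb C$.*

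*Proof.* By (S), both $D_-^2$ and $\gamma$ are multiples of $N^2$. Their eigenvalues $c^2$ and $1/b$ differ. So $D_-^2=0$ and $N^2=2\gamma$.

Proposition 2.3 gives $\mathcal K=\Sigma\oplus W_0$. The subspace $W_0$ is $f$-stable, because $aN-f^*N$ is nef. The formula for $w^2$ shows that $b^{1/2}f^*$ is a Euclidean isometry of $W_0$. On $\Sigma$, the map $f^*$ has finite order. So $f^*$ is semisimple on $\mathcal K$.

Let $V_\pm=N^1(X)/\ker D_\pm$, with the Lorentz forms $D_\pm\cdot x\cdot y$. The maps $a^{1/2}f^*$ on $V_+$ and $c^{1/2}f^*$ on $V_-$ are isometries. The class $D_\mp$ has nonzero image in $V_\pm$. Fact (L) now gives the following.

- On $V_-$, the map $f^*$ is semisimple. The eigenvalues $a$ and $b$ are simple, the $b$-eigenline is not orthogonal to $D_+$, and all other eigenvalues have modulus $c^{-1/2}$.
- If $c<b$, then $f^*$ is semisimple on $V_+$. The eigenvalues $c$ and $b$ are simple, the $b$-eigenline is not orthogonal to $D_-$, and all other eigenvalues have modulus $a^{-1/2}$.
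- If $c=b$, all eigenvalues on $V_+$ have modulus $b=a^{-1/2}$, because none can have smaller modulus.

Since $N^1(X)/\mathcal K$ embeds in $V_+\oplus V_-$, this proves (a).

If $b=1$, the only eigenvalue of modulus one on $V_\pm$ is the simple eigenvalue $b$. The classes in (c) therefore have zero image in both $V_+$ and $V_-$. This proves (c).

For (b), let $N^1_r$ denote the generalized $r$-eigenspace. The nonzero functional $\gamma$ vanishes on every $N^1_r$ with $r\ne b$. So it suffices to show that $f^*$ is semisimple on $N^1_b$.

Let $x\in N^1_b\cap\ker D_+$. Its image in $V_-$ lies on the $b$-eigenline and is orthogonal to $D_+$, so it is zero. Thus $x\in\mathcal K$. The eigenvalues on $\mathcal K$ have modulus at least one, so $x=0$. Hence $N^1_b$ maps isomorphically onto the generalized $b$-eigenspace of $V_+$. This settles the case $c<b$.

Suppose $c=b$. The algebraic unit $b<1$ has a Galois conjugate $b'$ with $|b'|>1$. The space $N^1_{b'}$ has zero image in $V_+\otimes\mathbb C$. It is therefore an extension of a subspace of $V_-\otimes\mathbb C$ by a subspace of $\mathcal K\otimes\mathbb C$, and $f^*$ is semisimple on both. So the Jordan blocks for $b'$ have size at most $2$. By Galois conjugation the same holds for $b$. By (L), applied to $V_+$, these blocks have size $1$. ∎

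## 4. Proof of Theorem A

After a functorial resolution we may assume that $X$ is smooth. We may also assume $\lambda_1>\lambda_2$, so $b<1$. Every iterate of $f$, and every lift of $f$ to a generically finite cover, has distinct dynamical degrees and is therefore primitive.

If $q(X)>0$, Lemma 3.1(a) proves the theorem with $G$ trivial, since birational self-maps of abelian varieties are regular. From now on, assume $q(X)=0$.

### 4.1. A nef and big class

If $N^3>0$, then $D_+\cdot D_-^2>0$. This forces $ac^2=1$, that is, $b=c$. In this case put $L=D_-$. If $N^3=0$, take $L$ from Proposition 3.2(b). In both cases $f^*L=bL$, and $L+tN$ is big for $t\gg0$.

**Lemma 4.1.**

(a) *No eigenvalue of $f^*$ on $N^1(X)/\Sigma$ is a root of unity. In particular, $K_X\in\Sigma$.*

(b) *The classes $D_+$, $D_-$ and $L$ are numerically trivial on every periodic curve or surface.*

*Proof.* (a) If $N^3=0$, this follows from Proposition 3.2(a).

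Suppose $N^3>0$ and $f^{m*}x-x\in\Sigma$ for some $m\geq1$. Since $\Sigma\subset\mathcal K$, invariance of intersection numbers gives
$$x^2\cdot D_\pm=x\cdot\gamma=x\cdot D_-^2=0.$$
So $x^2\cdot N=x\cdot N^2=0$. By (H), $x\in\ker N$, and $\ker N=\Sigma$ by Proposition 2.3.

(b) Replacing $f$ by an iterate, we may assume the subvariety is invariant. For a curve the claim is clear, because $a,b,c\ne1$.

For a surface, $f$ lifts to the minimal resolution of its normalization. There it acts as an integral Lorentz isometry on divisor classes. By (L), any positive eigenvalue $r\neq1$ of this isometry is Galois conjugate to $1/r$. So it suffices to show that none of $a,b,c$ is conjugate to its inverse.

Since $1/a<c$, the number $1/a$ is not an eigenvalue on $N^1(X)$. This deals with $a$. If $b=c=a^{-1/2}$, it also deals with $b$ and $c$.

Otherwise $N^3=0$. By Proposition 3.2(a), the possible moduli greater than one are $a$, $c^{-1/2}$ and $b^{-1/2}$. The number $1/c$ is none of these. The number $1/b$ can be one of them only if $c=b^2$. But then a conjugation $b\mapsto1/b$ would send $c$ to $1/c$, which we have excluded. ∎

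We use the standard properties of the augmented base locus $\mathbf B_+$ from [ELMNP]. The loci $\mathbf B_+(L+tN)$ decrease as $t$ grows. So they equal a fixed proper closed subset $Z$ for all $t\ge t_0$.

The class $b^{-1}f^*(L+tN)$ lies between $L+(tc/b)N$ and $L+(ta/b)N$, in the sense that the differences are nef. Taking $t$ large gives $f^{-1}(Z)=Z$.

Put $B=L+t_0N$. By Lemma 4.1(b), $B$ is numerically trivial on $Z$. It is positive on curves not contained in $Z$. So **$B$ is nef and big**.

Every $B$-trivial subvariety of positive dimension lies in $Z$, and $\mathbf B_+$ has no isolated points. Hence $Z$ is exactly the union of all periodic curves and surfaces. Its two-dimensional components are the $S_i$.

Let $V_Z\subset N^1(X)$ be the subspace of classes that are trivial on all curves in $Z$. It is defined over $\mathbb Q$ and contains $B$ and $N$. Classes in $V_Z$ near $B$ have $\mathbf B_+=Z$, so they are nef.

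### 4.2. Contracting $Z$

Take a rational class $B'\in V_Z$ near $B$. Choose a small ample $\mathbb Q$-divisor $H'$ and an integer $m$ such that $|m(B'-H')|$ has base locus $Z$.

Let $\mu:X_1\to X$ be the normalized blow-up of the base ideal, and let $E$ be the resulting Cartier divisor. Then $m\mu^*(B'-H')-E$ is free and $\mu$-ample, so $m\mu^*B'-E$ is ample. Since $\mu^*B'$ is numerically trivial on $E$, the bundle $\mathcal O_E(-E)$ is ample.

By the contraction theorem of Grauert and Artin [Gr, Ar], the connected components of $E$ can be contracted to points. We obtain a morphism
$$\pi:X\to Y$$
to a normal compact algebraic space, which identifies $U=X\setminus Z$ with the complement of finitely many points. We do not yet know that $Y$ is projective or klt.

Since $Y$ is normal, holomorphic functions on $U$ are constant and meromorphic functions on $U$ are rational. Since $q(X)=0$, a line bundle with class in $\Sigma$ is torsion on $U$. In particular, $K_U$ is torsion.

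Embed a neighbourhood of each point of $Y\setminus U$ in some $\mathbb C^n$, with the point at the origin, and fix a small radius $r$. We need the following maximum principle.

**(M)** *Let $u$ be plurisubharmonic (psh) near a shell $Y\cap\{r'\le|z|\le r\}$, with $r'>0$. Then the maximum of $u$ on the shell is attained on $|z|=r$.*

Indeed, for $x$ in the shell, intersect $Y$ with the affine complex hyperplane through $x$ orthogonal to $x$. The intersection has positive dimension everywhere and lies in $|z|\ge|x|$. Now apply the usual maximum principle to it.

In particular, every psh function on $U$ attains its maximum, so it is constant.

### 4.3. The tangent bundle is not stable

Put $\alpha=N\cdot B$. We first check that **$\alpha$ and $N^2$ are sums of movable eigenclasses with eigenvalues different from $1$.** For $N^2$ this is clear.

- If $b=c$, then $L+t_0D_-=\lim c^nf^{-n*}B$ is a nef eigenvector. The claim for $\alpha$ follows by expanding the product.
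- If $b>c$, then $\alpha=D_+\cdot L+D_-\cdot L+2t_0\gamma$. The first two terms are movable, because
$$D_+\cdot L=\lim\,(ab)^{-n}f^{n*}(D_+\cdot B),\qquad D_-\cdot L=\lim\,(bc)^{n}f^{-n*}(D_-\cdot B).$$

Let $\beta$ be one of these eigenclasses. The maximal destabilizing subsheaf of $T_X$ with respect to $\beta$ exists and is unique [GKP], so it is $f$-invariant. Its first Chern class is then invariant and has $\beta$-degree zero. Thus
$$c_1(F)\cdot\beta\le0\quad\text{for every subsheaf }F\subset T_X. \tag{4.1}$$

**Proposition 4.2.** *There is a subsheaf $F\subset T_X$ of rank $1$ or $2$ with $c_1(F)\cdot\alpha=0$.*

*Proof.* Suppose not. Then $c_1(F)\cdot\alpha<0$ for all $F$ of rank $1$ or $2$. We will construct a Hermitian metric on $U$ that $f$ multiplies by a constant, and then show that this contradicts positive entropy.

**Step 1: a stable polarization.** Write $B=\sum t_jB_j$, where $t_j>0$ and the $B_j$ are integral nef classes forming a basis of $V_Z$.

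The integers $c_1(F)\cdot B_i\cdot B_j$ are bounded above as $F\subset T_X$ varies. Among the $F$ with $c_1(F)\cdot B^2\ge-1$, they therefore take finitely many values. So does $c_1(F)\cdot\alpha$.

Now $(B+tN)^2=B^2+2t\alpha+t^2N^2$. By (4.1), for large $t$ the class $P=B+tN$ satisfies
$$c_1(F)\cdot P^2\le-1\quad\text{for all }F\subset T_X\text{ of rank }1\text{ or }2. \tag{4.2}$$
The numbers $a,b,c$, their squares and their pairwise products all differ from $1$. Since Chern classes are invariant,
$$K_X\cdot P^2=K_X^2\cdot P=c_2(X)\cdot P=0. \tag{4.3}$$
Fix an ample class $H$. The degrees of subsheaves against $P\cdot H$ and $H^2$ are bounded above. So $T_X$ is slope stable for $P+\varepsilon H$, for all small $\varepsilon>0$.

**Step 2: almost flat metrics.** Choose a $\mathbb Q$-divisor $R$ with stable base locus $Z$ such that $P-R$ is ample. Let $\theta$ be a smooth form in the class $P$. The sections of a multiple of $R$ give a Kähler current $\omega=\theta+dd^c\varphi$, where $\varphi$ is smooth on $U$ and tends to $-\infty$ along $Z$.

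Let $\omega_0\in H$ be a Kähler form, and choose $\psi_\varepsilon$ so that $\theta+\varepsilon\omega_0+dd^c\psi_\varepsilon$ is Kähler. Take a regularized maximum of $\varphi$ and $\psi_\varepsilon-C_\varepsilon$, with $C_\varepsilon\gg0$. This gives Kähler forms $\omega_\varepsilon\in P+\varepsilon H$ that equal $\omega+\varepsilon\omega_0$ on compact sets exhausting $U$.

By [UY], $T_X$ has an $\omega_\varepsilon$-Hermite–Einstein metric $h_\varepsilon$. Let $\Theta_\varepsilon$ be the trace-free part of its curvature. The Chern–Weil formula and (4.3) give
$$\int_X|\Theta_\varepsilon|^2\omega_\varepsilon^3=\text{const}\cdot(6c_2-2c_1^2)\cdot(P+\varepsilon H)=O(\varepsilon).$$

The torsion bundle $\det T_U$ has a flat metric. On $U$, rescale $h_\varepsilon$ conformally so that it induces this metric. Its curvature is then $\Theta_\varepsilon$, and its Chern connection is Yang–Mills.

The small-energy estimate for Yang–Mills connections [Na] bounds the curvature on a ball by its $L^2$ norm on a larger ball, once that norm is small. Hence $\Theta_\varepsilon\to0$ locally uniformly on $U$, with endomorphisms measured by $h_\varepsilon$.

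**Step 3: a nonzero limit.** Fix a Hermitian metric $g$ on $T_X$, and put $u_\varepsilon=\log\operatorname{tr}_gh_\varepsilon$. This is the logarithm of the squared norm of the holomorphic map $\mathrm{id}:(T_U,g)\to(T_U,h_\varepsilon)$. So on each compact subset of $U$ we have $dd^cu_\varepsilon\ge-C\omega_0$ for small $\varepsilon$.

Let $U_0\subset U$ be the compact complement of the balls $|z|<r$. Multiply $h_\varepsilon$ by a constant so that $\max_{U_0}u_\varepsilon=0$. On any given shell, $u_\varepsilon+C'|z|^2$ is psh for some $C'$ independent of small $\varepsilon$. By (M), the $u_\varepsilon$ are locally uniformly bounded above on $U$.

By Uhlenbeck's gauge theorem [Uh], on small balls in $U$ there are $h_\varepsilon$-unitary frames in which the connection matrices tend uniformly to zero. Write the identity map as a matrix $\Phi_\varepsilon$, from a fixed holomorphic frame to these frames. Then $\Phi_\varepsilon$ is bounded, and $\bar\partial\Phi_\varepsilon\to0$ uniformly. A subsequence therefore converges locally uniformly to a holomorphic $3\times3$ matrix $\Phi$.

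By a diagonal argument, a subsequence of the $h_\varepsilon$ converges on $U$ to a semidefinite Hermitian form $k$. Locally $k(v)=|\Phi v|^2$. The normalization on $U_0$ gives $k\neq0$.

**Step 4: nondegeneracy.** Let $\mathcal P$ be the set of semidefinite Hermitian forms on $T_U$ that are locally of the form $|\Psi v|^2$, with $\Psi$ a holomorphic matrix having any number of rows. This set is closed under sums, positive multiples and $f^*$. We claim that every nonzero $k'\in\mathcal P$ is positive definite and has constant determinant with respect to the flat metric on $\det T_U$.

Suppose the generic rank of $k'$ is $\rho\in\{1,2\}$. Meromorphic functions on $U$ are rational, so the kernel of $k'$ is generically a saturated algebraic subsheaf $F\subset T_X$. Put $\mathcal Q=\det(T_X/F)$. The maps $\wedge^\rho\Psi$ define a singular metric on $\mathcal Q|_U$ for which $\log|\sigma|$ is psh for every local holomorphic section $\sigma$.

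Since $\pi_*\mathcal Q$ is coherent, $\mathcal Q$ has a nonzero section $\sigma$ near each connected component of $Z$. By (M), $\log|\sigma|$ is bounded above near that component. Let $\Delta\in\Sigma$ be the sum of the parts of the divisors of these sections that lie in $Z$.

The induced psh weights on $\mathcal Q^{-1}(\Delta)|_U$ are then bounded above near general points of each $S_i$. They extend across those points, and then across the remaining subset of codimension at least two. So $\Delta-c_1(\mathcal Q)$ is pseudoeffective.

Since $\Delta\cdot P^2=K_X\cdot P^2=0$, this gives $c_1(F)\cdot P^2\ge0$, contradicting (4.2).

So the generic rank is $3$. Then $\log\det k'$ is psh on $U$ and not identically $-\infty$, so it is constant. This proves the claim.

**Step 5: $f^*k$ is a constant multiple of $k$.** Apply Step 4 to $k+sf^*k$ for $s\ge0$. It shows that the eigenvalues of $f^*k$ relative to $k$ are constant on $U$.

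The matrices $\Phi$ are invertible, so $k$ has local holomorphic orthonormal frames. In such a frame, write $f^*k=|\Psi v|^2$. The trace $\sum|\Psi_{ij}|^2$ is constant, so $\Psi$ is constant.

Let $\nu>0$ be the least eigenvalue. Then $f^*k-\nu k$ lies in $\mathcal P$ and is degenerate. By Step 4, $f^*k=\nu k$.

**Step 6: contradiction.** By the Gromov–Yomdin theorem, $h_{\rm top}(f)=\log\lambda_1$.

If $f^m(S)=S$ for a surface $S$, then
$$f^{mn*}H\cdot H\cdot S=H\cdot f^{-mn*}H\cdot S.$$
So the lift of $f^m$ to an equivariant resolution of $S$ has dynamical degree at most $\lambda_2^m$. Automorphisms of curves have zero entropy. Hence $h_{\rm top}(f|_Z)\le\log\lambda_2$.

By the variational principle, $f$ has an ergodic probability measure of entropy greater than $\log\lambda_2$. This measure gives no mass to $Z$. By Ruelle's inequality for $f$ and $f^{-1}$, it has both a positive and a negative Lyapunov exponent.

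But almost every orbit returns infinitely often to some compact subset of $U$, where $k$ and $g$ are comparable. Since $f^*k=\nu k$, all Lyapunov exponents equal $\frac12\log\nu$. This is a contradiction. ∎

### 4.4. A line subsheaf that is torsion on $U$

Take $F$ from Proposition 4.2. By (4.1) we may assume that $F$ is saturated. Also by (4.1), $c_1(F)$ has degree zero on each eigenclass occurring in $\alpha$.

If $F$ has rank one, put $\mathcal L=F\subset T_X$. If it has rank two, put $\mathcal L=(T_X/F)^*\subset\Omega_X$. In either case, the line subsheaves $\mathcal L_n=f^{n*}\mathcal L$ all have $\alpha$-degree zero.

Let $e\geq1$ be minimal such that $\mathcal L_0,\dots,\mathcal L_e$ are generically dependent. Then $\mathcal L_0,\dots,\mathcal L_{e-1}$ and $\mathcal L_1,\dots,\mathcal L_e$ have the same generic span. Its saturation $\mathcal G$ is $f$-invariant, so $c_1(\mathcal G)\in\Sigma$ by Lemma 4.1(a). Moreover,
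$$c_1(\mathcal G)=\sum_{n<e}c_1(\mathcal L_n)+\Delta$$
with $\Delta$ effective. It follows that $\Delta\cdot N\cdot B=0$.

Suppose $S$ is a component of $\Delta$ not contained in $Z$. Then $B|_S$ is nef and big, so the Hodge index theorem shows that $S$ is $N$-trivial. But all $N$-trivial surfaces lie in $Z$. Hence $\Delta\in\Sigma$, and
$$(1+f^*+\dots+f^{(e-1)*})\,c_1(\mathcal L)\in\Sigma.$$
By Lemma 4.1(a), this operator is invertible on $N^1(X)/\Sigma$. So $c_1(\mathcal L)\in\Sigma$, and $\mathcal L|_U$ is torsion.

### 4.5. The abelian cover

We use the following observation. If a smooth variety has only constant regular functions and has a smooth projective compactification with $q=0$, then its first Betti number is zero. Otherwise the boundary divisors would satisfy a relation in cohomology, and this would give a nonconstant unit.

Hence $H_1(U,\mathbb Z)$ is finite. Let $U'\to U$ be the maximal abelian étale cover. Every automorphism of $U$ lifts to $U'$, and every torsion line bundle on $U$ becomes trivial on $U'$.

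Let $X'$ be the functorial resolution of the normalization of $X$ in $\mathbb C(U')$. Let $Y'$ be the normalization of $Y$ in the same field. Then $Y'\setminus U'$ is finite, so holomorphic functions on $U'$ are constant. A lift $f'$ of $f$ acts on both $X'$ and $Y'$.

**Claim: $q(X')>0$.** Suppose not. Then $b_1(U')=0$. The bundle $K_{U'}$ is trivial, and by §4.4 there is a nonzero regular vector field or $1$-form on $U'$.

A closed holomorphic $1$-form on $U'$ is exact, and hence zero. So a nonzero $1$-form has nonzero exterior derivative. Since $\Omega^2_{U'}\cong T_{U'}$, there is a nonzero vector field on $U'$ in either case.

Vector fields on $U'$ extend to the normal space $Y'$. So $\Gamma=\operatorname{Aut}^0(Y')$ is a connected algebraic group of positive dimension, and it is normalized by $f'$. Its field of invariant rational functions is $f'$-stable and has transcendence degree at most $2$. By primitivity this field is $\mathbb C$. By Rosenlicht's theorem, $\Gamma$ has a dense orbit.

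Thus there are three vector fields with nonzero wedge product. Since $K_{U'}$ is trivial and functions are constant, this wedge product vanishes nowhere on $U'$. Every vector field is then a constant linear combination of these three. So $\dim\Gamma=3$, and $U'$ lies in a single orbit $\Gamma/\Gamma_0$ with $\Gamma_0$ finite.

The group $\Gamma$ is not affine, because $U'$ has no nonconstant functions. By Chevalley's theorem, $\Gamma$ has an abelian variety of positive dimension as a quotient. Then $\Gamma/\Gamma_0$ also maps onto such an abelian variety, contradicting $q(X')=0$. This proves the claim.

By Lemma 3.1(a), $X'$ is birational to an abelian threefold $A$. The deck group $G$ and the map $f'$ act regularly on $A$, and $f'$ normalizes $G$. The threefold $X$ is birational to $A/G$. After dividing $A$ by the translations in $G$, we may assume that $G$ contains no nontrivial translation.

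Some iterate $f'^m$ commutes with $G$. Suppose $\sigma\in G$ has a linear part $\sigma_0$ with eigenvalue $1$. Then the identity component of $\ker(\sigma_0-1)$ is a nonzero abelian subvariety, stable under the linear part of $f'^m$. By primitivity it is all of $A$, so $\sigma=1$. Hence every nontrivial element of $G$ has finitely many fixed points.

The eigenvalues of the linear part of $f'^m$ have moduli $a^{m/2}>b^{m/2}\ge c^{m/2}$. The top eigenline is $G$-stable, and by the previous paragraph $G$ acts faithfully on it. So $G$ is cyclic.

Finally, an automorphism commuting with $f$ preserves $Z$, because $Z$ is the union of the periodic curves and surfaces. It therefore lifts to $U'$, and hence to $A$. This proves Theorem A. ∎

### Proof of Corollary D

By [DS, Theorems 4.3 and 4.7], in the form given in [Z2, Lemma 3.4], there are nef common eigenvectors $L_1,L_2,L_3$ with $L_1\cdot L_2\cdot L_3>0$. The logarithms of their characters $\chi_i$ embed $\mathbb Z^2$ as a lattice in the plane $x_1+x_2+x_3=0$.

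Choose $g$ with $\chi_i(g)\ne1$ for all $i$. Since $\sum L_i$ is nef and big,
$$\lambda_1(g)=\max_i\chi_i(g),\qquad\lambda_2(g)=1/\min_i\chi_i(g).$$
The ratio $\lambda_2(g)/\lambda_1(g)$ is the middle value among the $\chi_i(g)$, so it is not $1$. Now apply Theorem A to $g$. ∎

## 5. Proof of Theorem B

**Lemma 5.1.** *Let $u,v$ be nef classes on a smooth projective threefold $X$, with $u^2\cdot v=0$ and $K_X\cdot u\cdot v<0$. Then $u$-trivial curves cover $X$.*

*Proof.* Fix an ample class $H$. Choose rational ample classes within $O(\varepsilon)$ of $u$ and $v$. Let $C$ be a complete intersection curve of multiples of them through a given point.

By the Miyaoka–Mori theorem [Ko, II.5.8], there is a rational curve $R$ through that point with
$$(u+\varepsilon H)\cdot R\le 6\,\frac{(u+\varepsilon H)\cdot C}{-K_X\cdot C}=O(\varepsilon).$$
So $H\cdot R$ is bounded, and $u\cdot R=O(\varepsilon)$. Curves of bounded degree have finitely many numerical classes. Hence $u\cdot R=0$ for small $\varepsilon$. ∎

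The next lemma involves no automorphism. We keep the notation $N$, $\gamma$ and $\mathcal K$.

**Lemma 5.2.** *Let $D_\pm$ be nef classes on a smooth projective threefold $X$, with $D_\pm^2=0$ and $\gamma\ne0$. Assume:*

(i) *$N$-trivial curves do not cover $X$;*

(ii) *every prime divisor $S$ with $S\cdot\gamma=0$ is $N$-trivial;*

(iii) *$K_X\in\mathcal K$.*

*Let $P\in\mathcal K$ be such that $P+tN$ is nef for some $t$. If $(K_X-P)\cdot P\cdot v=0$ for some nef and big class $v$, then $P=0$.*

*Proof.* Suppose $P\neq0$. Applying (S) to $(P+tN)^2$, and then using (H), gives $P^2=-\tau^2N^2$ with $\tau>0$.

Fix $s>0$, and put $N_s=sD_++s^{-1}D_-$ and $u_t=P+tN_s$. Then
$$u_t^2=(t^2-\tau^2)N^2,\qquad u_t\cdot\gamma=0,\qquad u_t^3=\operatorname{vol}(u_t)=0.$$
The set of $t$ for which $u_t$ is nef is a half-line $[t_1,\infty)$ with $t_1\ge\tau$.

We show that $t_1=\tau$. Suppose $t_1>\tau$, and put $u=u_{t_1}$. By (S), the curves in a covering family of $u$-trivial curves would have class proportional to $u^2$. They would then be $N$-trivial, contrary to (i).

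So Lemma 2.2(b) applies to $u$. The $u$-trivial curves in a very general $H$ have the form $S\cap H$ with $u\cdot S=0$. For such $S$ we have $S\cdot\gamma=0$, so $N_s\cdot S=0$ by (ii). By (P), $u_t|_H$ is nef for $t$ slightly less than $t_1$. By Lemma 2.1, $u_t$ is nef, contradicting the definition of $t_1$.

Thus $P+\tau N_s$ is nef with square zero, and
$$K_X\cdot(P+\tau N_s)\cdot v=P^2\cdot v=-\tau^2N^2\cdot v<0.$$
By Lemma 5.1, for every $s>0$ there is a covering family of curves $C$ with
$$P\cdot C+\tau\,(sD_+\cdot C+s^{-1}D_-\cdot C)=0.$$
There are only countably many curve classes, so one class satisfies this equation for infinitely many $s$. That class is $N$-trivial, contradicting (i). ∎

*Proof of Theorem B.* Here $b=1$ and $D_\pm^2=0$, so $N^3=0$. If $\delta<0$, Lemma 5.1 with $u=v=N$ contradicts Lemma 3.1(b). So $\delta\ge0$. Assume now that $\delta=0$.

If $q(X)>0$, the Albanese map is birational. So (2) holds, and $K_X$ is an effective sum of exceptional divisors, which are periodic. They have $\gamma$-degree zero because $\delta=0$. By Proposition 3.2(c) they are $N$-trivial, so (1) holds too.

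Assume $q(X)=0$. Then (i), (ii) and (iii) follow from Lemma 3.1(b), Lemma 3.1(c) and Proposition 3.2(c). Write $K_X=E+P$ with $E\in\Sigma$ and $P\in W_0$. Since $E\cdot P=0$, Lemma 5.2 gives $P=0$. This proves (1).

For (2), let $V\subset N^1(X)$ be the kernel of the minimal polynomial of $\lambda_1$, evaluated at $f^*$. This subspace is defined over $\mathbb Q$. Since $\lambda_1$ is a Salem number, Proposition 3.2(c) gives
$$V=\mathbb RD_+\oplus\mathbb RD_-\oplus V',\qquad V'\subset W_0.$$
So $N$ is an interior point of $\operatorname{Nef}(X)\cap V$ in $V$. Choose a Cartier divisor $D$ whose class is also an interior point. Then $D-\varepsilon N$ and $N-\varepsilon D$ are nef for small $\varepsilon>0$.

Run a $(K_X+7D)$-minimal model program. Each ray it uses is $K$-negative, and is spanned by a curve $C$ with $-K\cdot C\le6$ [KM, Theorem 3.7]. Since $D$ is nef and Cartier, $D\cdot C=0$, and hence $D_\pm\cdot C=0$. So at every step $D$ descends as a nef Cartier divisor, and $D_\pm$ descend as nef classes.

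This is a sequence of steps of the $K_X$-minimal model program, so it terminates. By (i), it cannot end with a Mori fibre space. It therefore ends with a terminal threefold $Y$ on which $K_Y+7D$ is nef.

All flipping and flipped curves are $N$-trivial. Each contracted divisor is covered by $N$-trivial curves, so it has $\gamma$-degree zero. It is then $N$-trivial by (ii).

Take a smooth $\widetilde X$ dominating all the steps, which is an isomorphism over the open set where they are all isomorphisms. Let $p:\widetilde X\to X$ and $p':\widetilde X\to Y$ be the two morphisms. Every divisor that is exceptional for $p$ or $p'$ maps into one of the loci just described, so it is $N$-trivial.

Hence (i), (ii) and (iii) hold on $\widetilde X$, and $P=p'^*K_Y$ lies in $\mathcal K$. Moreover, $P+tN$ is nef for $t\gg0$. Let $v$ be the pullback of an ample class on $Y$. Since $K_{\widetilde X}-P$ is $p'$-exceptional, $(K_{\widetilde X}-P)\cdot P\cdot v=0$. Lemma 5.2 gives $K_Y\equiv0$. ∎

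*Remark.* The generalised abundance theorem announced in [OA] would make $D$ numerically semiample on $Y$. Then $N$-trivial curves would cover $X$. Granting that result, an automorphism with $\lambda_1=\lambda_2$ a Salem number and $\delta\le0$ is always imprimitive. We do not use this.

## 6. Proof of Theorem C

Assume that all iterates of $f$ are primitive and that $\lambda_1\ge\lambda_2$.

If $K_X$ is nef, it is semiample by threefold abundance. As in Lemma 3.1(a), $\kappa(X)=0$, so $K_X\equiv0$.

Otherwise, let $R$ be any $K_X$-negative extremal ray, with contraction $\pi:X\to Y$. Suppose first that $\pi$ is of fibre type. Then $\pi^*N^1(Y)$ is a hyperplane contained in the cubic $\{x^3=0\}$. There are at most three such hyperplanes; this is Wiśniewski's observation, used in [Le]. So an iterate of $f$ descends to $Y$. By primitivity, $Y$ is a point. Then $\rho(X)=1$, which contradicts positive entropy.

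Thus either every such ray is flipping, which is case (4), or we may take $\pi$ to be divisorial. Gorenstein terminal threefolds have no flipping contractions [Cu]. So it remains to show that a divisorial ray $R$ is periodic.

Let $E$ be the exceptional divisor. The curves in $E$ span a subspace of $N_1(X)$ of dimension at most two, and such a subspace contains at most two extremal rays. So it suffices to show that $E$ is periodic.

Let $\widetilde X$ be an equivariant resolution of $X$. If $q(\widetilde X)>0$, then $\kappa(X)=0$. All the divisors $f^n(E)$ are covered by $K_X$-negative curves, so they lie in one fixed pluricanonical divisor. Hence $E$ is periodic.

Assume $q(\widetilde X)=0$, and suppose $E$ is not periodic. Choose $D_\pm$ on $X$ and pull them back to $\widetilde X$. Lemma 3.1(c) gives
$$E\cdot D_+\cdot D_->0. \tag{6.1}$$

The form $E\cdot x\cdot y$ on $N^1(X)$ is rational and has rank at most two. The class $D_+$ is isotropic for it and, by (6.1), is not in its kernel. So the rank is two, and $\pi(E)$ is a curve.

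The pullback of an ample divisor on $Y$ spans a rational isotropic line modulo the kernel. Hence both isotropic lines are rational. After scaling $D_+$, the curve class $D_+\cdot E$ is therefore rational.

Put $E_n=f^n(E)$. Then
$$D_+\cdot E\cdot E_n=a^n\,D_+\cdot E\cdot E_{-n}.$$
Both intersection numbers are rational. For $n\neq0$, the number $a^n$ is an algebraic unit other than $\pm1$, so it is irrational. Hence both intersection numbers vanish.

So the classes $E_n$ are pairwise orthogonal for the form $D_+\cdot x\cdot y$. They are also isotropic, since otherwise they would be infinitely many linearly independent classes. By (H), they span a line modulo $\ker D_+$.

Therefore $f^*$ preserves the rational line spanned by $D_+\cdot E$, and it acts on this line by $\pm1$. Since $f^*D_-=cD_-$ with $0<c<1$, we get $D_-\cdot D_+\cdot E=0$. This contradicts (6.1).

So $R$ is periodic, and an iterate of $f$ descends to $Y$. ∎
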